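# SOLUTION OF THE KPI EQUATION WITH SMOOTH INITIAL DATA OF ARBITRARY SIZE

Claude

*Autonomous unpublished manuscript*

**Abstract.** The initial value problem for the Kadomtsev–Petviashvili I (KPI) equation is solved by a spectral transform for every real datum in the Schwartz space, and in a larger class that contains lumps. No small norm, no constraint such as $\int dx\,u(0,x,y)=0$ and no hypothesis on the discrete spectrum is imposed. The spectral datum is a single positive quadratic form, built from the Jost solution on one line $\mathrm{Im}\,k=\kappa$, where the direct problem is solved by a convergent series. This form evolves linearly in time and determines the potential. The inverse problem is an extremal problem in a Hardy space. It always has exactly one solution, and $u(t,x,y)$ is a limit of logarithmic derivatives of the minimum.

## 1 Introduction

The KPI equation [1] for a real function $u$,
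$$(u_t-6uu_x+u_{xxx})_x=3u_{yy},\qquad u(0,x,y)=u_0(x,y),\tag{1.1}$$
has as its spectral problem [2] the non-stationary Schrödinger equation
$$L\Phi\equiv(-i\partial_y+\partial_x^2-u)\Phi=0.\tag{1.2}$$
Manakov [3] and Fokas and Ablowitz [4] turned the inverse problem for (1.2) into a nonlocal Riemann–Hilbert problem on the real axis. Boiti, Pempinelli and Pogrebkov [5, 6] applied this method to Schwartz data free of constraints. They found that the solution obeys
$$u_t-6uu_x+u_{xxx}=3\int_{-t\infty}^x dx'\,u_{yy}(t,x',y),\tag{1.3}$$
that $\int dx\,u=0$ for $t\ne0$, and that $u_t$ in general jumps at $t=0$.

Their construction presupposes Jost solutions that are analytic in both half planes, up to the real axis. A small norm guarantees this. The rigorous solutions of (1.1) by this method, due to Zhou [7] and, without constraints, to Fokas and Sung [8], assume a smallness that excludes lumps. So does the recent work [9]. Lumps correspond to poles of the Jost solutions, which may be multiple [10]. For a general datum one would have to control the number of poles, their orders and their approach to the real axis. PDE methods need no smallness, either for global existence [11, 12] or for the generation of the constraint [13], but they give no formula for the solution. We know of no spectral solution of (1.1) that is valid for all Schwartz data.

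Here we give one, by staying away from the real axis altogether. Write
$$u(x,y)=\int d^2p\,e^{-ip_1x+ip_2y}\,v(p),\qquad v=\hat u .$$
Let $\mathcal Y$ be the space of functions $F(p)$ for which all the norms $\|F\|_n=\|\langle p\rangle^nF\|_{L^6}$ are finite, where $\langle p\rangle=(1+|p|^2)^{1/2}$. Let $\mathcal X$ consist of the real $u$ with $\hat u\in\mathcal Y$. By the Hausdorff–Young inequality, $\mathcal X$ contains every real function whose derivatives of all orders lie in $L^{6/5}$. In particular it contains the real Schwartz functions and the lump.

For $|\mathrm{Im}\,k|\ge\kappa_0=1+c_0\|u\|_{L^2}^2$, with $c_0$ an absolute constant, the equation
$$F_k=v+v*(g_kF_k),\qquad g_k(p)=\frac1{p_2-p_1^2-2kp_1},\tag{1.4}$$
is solved by iteration (Lemma 2). It gives the Jost function
$$\mu(x,y|k)=1+\int d^2p\,e^{-ip_1x+ip_2y}\,g_k(p)F_k(p).\tag{1.5}$$
The $L^2$ norm is conserved by (1.1), so one number $\kappa>\kappa_0$ serves for all times. Fix it. Let $\Gamma=\mathbb R+i\kappa$, and let $\mathcal H\subset L^2(\Gamma,dk/2\pi)$ be the Hardy space of the half plane $\mathrm{Im}\,k>\kappa$. For $f\in L^2(\Gamma)$ define
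$$(T_yf)(x)=\frac1{2\pi}\int_\Gamma dk\,e^{-ikx}\mu(x,y|k)f(k),\qquad Q_u(f)=\int dx\,|(T_0f)(x)|^2\in[0,\infty].\tag{1.6}$$
The form $Q_u$ is our spectral datum. Finally put $\theta=-ikx+ik^2y-4ik^3t$. For $t>0$ the function $e^{-\theta}$ decays like a Gaussian along $\Gamma$.

**Theorem.** *Let $u_0\in\mathcal X$ and $Q=Q_{u_0}$. Let $u\in C(\mathbb R;\mathcal X)$ be the solution of (1.1), and let $\mu(t,x,y|k)$ be the Jost function of $u(t)$.*

*i) For all $t\ge0$ and $f\in L^2(\Gamma)$,*
$$Q_{u(t)}(f)=Q\big(e^{4ik^3t}f\big).\tag{1.7}$$

*ii) For all $t>0$, $(x,y)\in\mathbb R^2$ and $\mathrm{Im}\,z>\kappa$, the minimum*
$$m(t,x,y|z)=\min\big\{Q(e^{-\theta}h):\ h\in\mathcal H,\ h(z)=1\big\}\tag{1.8}$$
*is finite and positive, and it is attained at exactly one $h_*$. Moreover*
$$\frac1m=\int_0^\infty ds\,e^{-2s\,\mathrm{Im}\,z}\,|\mu(t,x+s,y|\bar z)|^2,\qquad \mu(t,x,y|\bar z)=\lim_{\lambda\to+\infty}\frac{\lambda h_*(i\lambda)}m.\tag{1.9}$$

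*iii) For $t>0$,*
$$u(t,x,y)=\lim_{\lambda\to+\infty}\lambda\,\partial_x\log m(t,x,y|i\lambda).\tag{1.10}$$
*The error is $O(\lambda^{-2/3})$, uniformly in $x$, $y$ and bounded $t$.*

*iv) The form $Q$ determines $u_0$.*

Negative times are covered by the symmetry $(t,x)\to(-t,-x)$. The right side of (1.10) involves only the Jost function of $u_0$ on the line $y=0$. In Section 3.3.3 we also express $m$ through Fredholm determinants, and we show by an example how a lump can be recorded in the set on which $Q$ is finite. In Section 3.3.4 we recover (1.3) for Schwartz data of any size.

We take the existence of $u$ from the PDE theory of [12]; what is new is the linearization and its inversion. We do not characterize the forms that occur as $Q_u$.

Several ideas come from elsewhere. Positivity and triangular factorization underlie [7]. In one space dimension, contours that pass above the discrete spectrum were used in [14, 15], and a spectral parameter that is large in terms of a conserved norm in [16]. The minimum (1.8) is an analogue of the Christoffel function of Szegő, Krein and de Branges; see [17]. The kernel in the proof of Lemma 3 is the Cauchy–Baker–Akhiezer kernel of [18]. Lemma 1 combines Kato's weighted identity [19] with a convexity argument in the spirit of [20]. For the Benjamin–Ono equation, a formula of a different kind that is valid for data of any size was found by Gérard [21].

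## 2 The Linear Equation

The second operator of the Lax pair will lead to an equation of the form
$$\phi_\tau=4\phi_{xxx}+a\phi_x+\tfrac12a_x\phi+ib\phi,\qquad 0<\tau\le\tau_* .\tag{2.1}$$
Its right side is formally skew-adjoint. However, our solutions may grow exponentially as $x\to+\infty$, and we must exclude that an infinite $L^2$ norm becomes finite. Let $L^2_\kappa$ be the space with norm $\|e^{-\kappa x}\phi\|_{L^2(\mathbb R)}$.

**Lemma 1.** *Let $a,b$ be real and continuous on $[0,\tau_*]\times\mathbb R$, together with all their $x$-derivatives, and let $a,a_x,a_{xx},b_x$ be bounded. Let $\phi$ solve (2.1). Suppose that $\partial_x^l\phi$ is continuous and $O(e^{\kappa x})$ for $0\le l\le4$, locally uniformly in $\tau>0$, and that $\phi(\tau)\to\phi(0)$ in $L^2_\kappa$ as $\tau\to0$. Then*
$$N(\tau)=\int dx\,|\phi(\tau,x)|^2\in[0,\infty]$$
*is constant on $[0,\tau_*]$.*

*Proof.* For a real weight $\varrho(\tau,x)$, integration by parts gives
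$$\frac d{d\tau}\int\varrho|\phi|^2=12\int\varrho_x|\phi_x|^2+\int(\varrho_\tau-4\varrho_{xxx}-a\varrho_x)|\phi|^2.\tag{2.2}$$
We use the weights
$$W=\frac{\log(1+e^{-3\kappa x})}{3\kappa},\qquad \rho=-W'=\frac1{1+e^{3\kappa x}},\qquad\sigma=W''>0 .$$
They satisfy $\rho\le3\kappa W$ and $|\rho^{(l)}|\le C_l\rho$. We evaluate them at $x-\xi(\tau)$, with $\xi'\ge0$, and set
$$M=\int W|\phi|^2,\qquad P=\int\rho|\phi|^2,\qquad D=\int\rho|\phi_x|^2,\qquad J=\xi'P-12D .$$
These integrals converge for $\tau>0$. The function $\phi_x$ solves (2.1) with the additional term $a_x\phi_x+(\frac12a_{xx}+ib_x)\phi$. Hence (2.2) gives
$$\begin{aligned}
M'&=J+O(P),\\
P'&=\int\sigma\big(\xi'|\phi|^2-12|\phi_x|^2\big)+O(P),\\
D'&=\int\sigma\big(\xi'|\phi_x|^2-12|\phi_{xx}|^2\big)+O(P+D),
\end{aligned}\tag{2.3}$$
with constants independent of $\xi$.

i) *Forward bound.* Take $\xi\equiv R$. Then $P'\le CP$, and $P$ is continuous at $\tau=0$. Integrating and letting $R\to\infty$, we obtain
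$$N(\tau)\le e^{C(\tau-\tau_0)}N(\tau_0),\qquad 0\le\tau_0\le\tau.\tag{2.4}$$

ii) *Backward bound.* Let $0<\tau_0<\tau<\tau_1$ and $N(\tau_1)<\infty$. We show that $N(\tau)<\infty$. We have
$$\int\sigma\big(\xi'^2|\phi|^2-24\xi'|\phi_x|^2+144|\phi_{xx}|^2\big)=\int\sigma|\xi'\phi+12\phi_{xx}|^2-12\xi'\int\sigma''|\phi|^2 .$$
Therefore (2.3) gives, for some $C_1\ge1$,
$$J'\ge\xi''P-C_1(\xi'P+P+D)=\tfrac{C_1}{12}J+\big(\xi''-\tfrac{13}{12}C_1\xi'-C_1\big)P .$$
Choose $\xi(\tau)=R\,(e^{3C_1(\tau-\tau_0)}-1)$ with $R\ge1$. Then the last bracket is nonnegative on $[\tau_0,\tau_1]$, so $e^{-C_1\tau/12}J$ is nondecreasing there.

If $J(\tau)\le0$, then $J\le0$ and $M'\le CM$ on $[\tau_0,\tau]$. If $J(\tau)>0$, then $J>0$ and $M'\ge-CM$ on $[\tau,\tau_1]$. In both cases
$$M(\tau)\le C\max\{M(\tau_0),M(\tau_1)\},$$
with $C$ independent of $R$.

Now $M(\tau_0)$ does not depend on $R$. Since $W(x-\xi)\le W(x)+\xi$, we have $M(\tau_1)\le C(1+R)$. Finally, $W(x-\xi(\tau))/R$ tends pointwise to a positive constant as $R\to\infty$. Dividing by $R$ and applying Fatou's lemma, we get $N(\tau)<\infty$.

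iii) *Conservation.* By i) and ii), $N$ is either identically infinite or locally bounded on $(0,\tau_*]$. In the first case $N(0)=\infty$ by (2.4).

In the second case let $\phi^\epsilon$ be a mollification of $\phi$ in $x$. It solves (2.1) with a source $r^\epsilon$, the commutator of the mollifier with $a\partial_x+\frac12a_x+ib$ applied to $\phi$. As $a$, $a_x$ and $b$ are Lipschitz in $x$, Friedrichs' lemma shows that $\|r^\epsilon(\tau)\|_{L^2}$ is bounded by $CN(\tau)^{1/2}$ and tends to zero. Apply (2.2), with this source, to $\phi^\epsilon$ and to a cutoff function of $x/R$. Since $\phi^\epsilon$ is locally bounded in $\tau$ with values in $H^1$, we may let $R\to\infty$. This gives
$$\|\phi^\epsilon(\tau_1)\|_{L^2}^2-\|\phi^\epsilon(\tau_0)\|_{L^2}^2=2\,\mathrm{Re}\int_{\tau_0}^{\tau_1}d\tau\,\langle r^\epsilon,\phi^\epsilon\rangle\longrightarrow0 .$$
So $N$ is constant on $(0,\tau_*]$. This constant is at least $N(0)$ by Fatou's lemma, and at most $N(0)$ by (2.4). $\Box$

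## 3 The Nonlinear Equation

### 3.1 The direct problem

Elements of $\mathcal Y$ lie in $L^1$ and $L^2$ with any polynomial weight. Thus $\mathcal Y$ is an algebra under convolution, and $\mathcal X\subset H^\infty(\mathbb R^2)$. Put $\mathcal V_kF=v*(g_kF)$.

**Lemma 2.** *There is an absolute constant $c_0$ with the following property. Let $u$ vary in a bounded subset of $\mathcal X$ on which $1+c_0\|u\|_{L^2}^2\le\kappa_0$, and let $|\mathrm{Im}\,k|\ge\kappa_0$. Then, with constants uniform in $u,k,x,y$:*

*i) The operator $1-\mathcal V_k$ has a bounded inverse in each norm $\|\cdot\|_n$. The solution $F_k\in\mathcal Y$ of (1.4) is holomorphic in $k$. If $v$ depends continuously, or in a $C^1$ way, on a parameter, so does $F_k$.*

*ii) For $F\in\mathcal Y$,*
$$\|\langle p\rangle^ng_kF\|_{L^1}\le C|k|^{-2/3}\|F\|_{n+3}.\tag{3.1}$$
*Hence $\mu-1$ and each of its derivatives in $x,y$ are $O(|k|^{-2/3})$. Moreover*
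$$-i\mu_y+\mu_{xx}-2ik\mu_x=u\mu,\qquad\text{and so}\qquad 2ik\mu_x=-u+O(|k|^{-2/3}).\tag{3.2}$$

*iii) The operator $T_y:L^2(\Gamma)\to L^2_\kappa$ is bounded, and it is norm continuous in $(u,y)$.*

*Proof.* i) The set $\{|g_k|>r\}$ has area $\pi/(2|\mathrm{Im}\,k|r^2)$. Thus $\|g_k\|_{L^{2,\infty}}\le C|\mathrm{Im}\,k|^{-1/2}$. The weight $\varpi=(1+\epsilon|p|)^n$ is submultiplicative, so the weak Young and Hölder inequalities give
$$\|\varpi\mathcal V_kF\|_{L^6}\le C\|\varpi v\|_{L^2}\|g_k\varpi F\|_{L^{3/2,\infty}}\le C'|\mathrm{Im}\,k|^{-1/2}\|\varpi v\|_{L^2}\|\varpi F\|_{L^6},$$
with $C'$ absolute. Choose $c_0$ so that $C'\kappa_0^{-1/2}\|v\|_{L^2}\le1/4$. For each $n$, choose $\epsilon>0$ so small, uniformly on the bounded set, that $C'\kappa_0^{-1/2}\|\varpi v\|_{L^2}\le1/2$. Then the Neumann series converges.

The operator $\mathcal V_k$ is linear in $v$. It is holomorphic in $k$ because
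$$g_{k'}=g_k\big(1-2(k'-k)p_1g_k\big)^{-1},\qquad |2p_1g_k|\le|\mathrm{Im}\,k|^{-1}\le1.\tag{3.3}$$
The remaining assertions follow.

ii) By scaling,
$$\int dp_2\,|g_k|^{6/5}=C\big(|\mathrm{Im}\,k||p_1|\big)^{-1/5}\le C|p_1|^{-1/5}.\tag{3.4}$$
So the strip $|p_1|\le1/|k|$ contributes $O(|k|^{-4/5})$ to $\int d^2p\,(\langle p\rangle^{-3}|g_k|)^{6/5}$. Outside the strip we use $2kp_1g_k=(p_2-p_1^2)g_k-1$, which gives $|g_k|\le\langle p\rangle^2(1+|g_k|)/|kp_1|$. By (3.4), this region contributes at most
$$C\int_{|p_1|>1/|k|}dp_1\,|kp_1|^{-6/5}\big(1+|p_1|^{-1/5}\big)\le C|k|^{-4/5}.$$
Hölder's inequality now gives (3.1). The first equation in (3.2) is the inverse Fourier transform of (1.4).

iii) By ii), $\mu-1$ is bounded in the Hardy space of $\mathrm{Im}\,k>\kappa_0$. The Paley–Wiener theorem gives
$$\mu(x,y|k)=1+\int_0^\infty ds\,K(x,y,s)e^{iks},\qquad C_K\equiv\sup_{x,y}\|e^{-\kappa_0s}K\|_{L^2_s}<\infty .$$
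Write $f(k)=\int dx\,e^{ikx}\chi(x)$. This identifies $L^2(\Gamma)$ with $L^2_\kappa$, and it identifies $\mathcal H$ with the functions $\chi$ supported in $[0,\infty)$. Then
$$T_yf=\chi+\mathcal K\chi,\qquad (\mathcal K\chi)(x)=\int_0^\infty ds\,K(x,y,s)\chi(x-s).\tag{3.5}$$
By the Cauchy–Schwarz inequality, $|\mathcal K\chi(x)|^2\le C_K^2\int_0^\infty ds\,e^{2\kappa_0s}|\chi(x-s)|^2$. Hence
$$\|\mathcal K\|_{L^2_{\kappa'}\to L^2_{\kappa'}}\le C_K\big(2(\kappa'-\kappa_0)\big)^{-1/2}\qquad\text{for every }\kappa'>\kappa_0.\tag{3.6}$$
For fixed $k$, the function $\mu(\cdot,y|k)\in L^\infty(\mathbb R)$ is continuous in $(u,y)$. Continuity of $T_y$ follows from dominated convergence in $k$ and the same estimate applied to differences. $\Box$

### 3.2 The inverse problem

In this subsection the potential and the point $(x,y)$ are fixed, and we omit $y$. For $h\in\mathcal H$ let
$$\psi_h(s)=\big(T_y(e^{ikx}h)\big)(x+s)=\frac1{2\pi}\int_\Gamma dk\,e^{-iks}\mu(x+s|k)h(k).$$
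By (3.5), $\psi_h$ lies in $L^2_\kappa$ and vanishes for $s<0$.

**Lemma 3.** *Let $\mathrm{Im}\,z>\kappa$.*

*i) For every $h\in\mathcal H$,*
$$h(z)=\int_0^\infty ds\,e^{izs}\,\overline{\mu(x+s|\bar z)}\,\psi_h(s).\tag{3.7}$$

*ii) Let $\Lambda=\int_0^\infty ds\,e^{-2s\,\mathrm{Im}\,z}|\mu(x+s|\bar z)|^2$. The minimum of $\|\psi_h\|_{L^2}^2$ over $h\in\mathcal H$ with $h(z)=1$ equals $1/\Lambda$. It is attained only at*
$$h_*(k)=\frac1\Lambda\int_0^\infty ds\,e^{i(k-\bar z)s}\,\overline{\mu(x+s|\bar k)}\,\mu(x+s|\bar z).\tag{3.8}$$

*Proof.* i) Both sides are continuous on $\mathcal H$. So we may assume that $h$ is rational, has its poles below $\Gamma$, and is $O(|k|^{-2})$. Put
$$\mu=\mu(\cdot|k),\qquad\tilde\mu=\overline{\mu(\cdot|\bar z)},\qquad q=\tilde\mu\mu-1,\qquad j=\tilde\mu\mu_x-\tilde\mu_x\mu .$$
Since $u$ is real, (3.2) gives
$$\mu_y=-i\mu_{xx}-2k\mu_x+iu\mu,\qquad\tilde\mu_y=i\tilde\mu_{xx}-2z\tilde\mu_x-iu\tilde\mu .$$
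Therefore $q_y+(k+z)q_x=-ij_x-(k-z)j$, that is,
$$i\big(p_2-(k+z)p_1\big)\hat q=-(p_1+k-z)\hat j .$$
Here $\hat q\in L^1$ by (3.1). For $k\in\Gamma$ we deduce
$$\int_0^\infty ds\,e^{-i(k-z)s}\big(1+q(x+s)\big)=\frac1{i(k-z)}+\int d^2p\,\frac{e^{-ip_1x+ip_2y}\,\hat q}{i(p_1+k-z)}=\frac1{i(k-z)}+r(k),$$
where
$$r(k)=\int d^2p\,\frac{e^{-ip_1x+ip_2y}\,\hat j(p)}{p_2-(k+z)p_1}.$$

We claim that $r$ is bounded and holomorphic in the whole half plane $\mathrm{Im}\,k\ge\kappa$. Indeed, $\widehat{\mu_x}=-ip_1g_kF_k$ is bounded and holomorphic with values in $\mathcal Y$, by (3.3). By (3.1) the same holds for $\hat j$. Also $\langle p\rangle^{-3}/(p_2-(k+z)p_1)$ is bounded and holomorphic with values in $L^{6/5}$, by the computations (3.3) and (3.4). This proves the claim.

By Fubini's theorem, the right side of (3.7) equals
$$\frac1{2\pi}\int_\Gamma dk\,h(k)\Big(\frac1{i(k-z)}+r(k)\Big).$$
Closing the contour upwards, we obtain $h(z)$.

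ii) We have $0<\Lambda<\infty$, since $\mu$ is bounded and tends to $1$ as $x\to\infty$. If $h(z)=1$, then (3.7) and the Cauchy–Schwarz inequality give $\|\psi_h\|_{L^2}^2\ge1/\Lambda$. Equality holds exactly when $\psi_h=\psi_*$, where
$$\psi_*(s)=\Lambda^{-1}e^{-i\bar zs}\mu(x+s|\bar z)\quad(s>0),\qquad\psi_*(s)=0\quad(s<0).$$
By (3.7), $\psi_h=\psi_*$ forces $h=h_*$. It remains to show that $h_*\in\mathcal H$ and $\psi_{h_*}=\psi_*$.

The function $h_*$ is holomorphic for $\mathrm{Im}\,k>\kappa_0$ and equals $1$ at $z$. It differs by $O(|k|^{-2/3})$ from $\int ds\,e^{iks}\psi_*(s)$, where $\psi_*\in L^1\cap L^2$. So $h_*\in\mathcal H$.

Choose $\kappa'\ge\kappa$ so large that the norm in (3.6) is less than $1$. Then $1+\mathcal K$ is invertible on the functions in $L^2_{\kappa'}$ supported in $[x,\infty)$. Hence $\psi_*=\psi_{h'}$ for some $h'$ in the Hardy space of $\mathrm{Im}\,k>\kappa'$, the integral being taken over $\mathbb R+i\kappa'$. Part i), applied with $\kappa'$ in place of $\kappa$, shows that $h'=h_*$ in that half plane. The inverse Laplace transform of $h_*$ does not depend on the line of integration, so (3.5) gives $\psi_{h_*}=\psi_*$. $\Box$

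### 3.3 The time evolution

#### 3.3.1 The global solution

As usual, we understand (1.1) in the integral form
$$v(t)=e^{-it\omega}v_0-3ip_1\int_0^tdt'\,e^{-i(t-t')\omega}(v*v)(t'),\qquad\omega=\frac{p_1^4+3p_2^2}{p_1}.\tag{3.9}$$
Let $H^{n,0}$ be the space of functions with $n$ derivatives in $x$ in $L^2(\mathbb R^2)$, and let $E^n=\{\varphi\in H^{n,0}:\partial_x^{-1}\varphi_y\in H^{n-1,0}\}$. We use two known results.

(A) The linear group is unitary on every $H^n(\mathbb R^2)$, so the classical energy method applies (see [22]). A datum in $H^\infty$ has a unique maximal solution that is continuous in $H^\infty$. This solution conserves the $L^2$ norm, and it continues as long as $\|\nabla u\|_{L^\infty}$ stays bounded.

(B) After a rescaling of $u$ and $y$, Theorems 1.1 and 1.3 of Guo and Molinet [12] give the following. Solutions are unique in $L^\infty_tH^{5,0}$. Next, let $\Psi$, $\Psi_y$ and all their $x$-derivatives be bounded on bounded time intervals, and let
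$$(\Psi_t-6\Psi\Psi_x+\Psi_{xxx})_x-3\Psi_{yy}=G_x,\qquad G\in C(\mathbb R_+;E^5).$$
Then every datum in $\Psi(0)+E^5$ has a solution with $u-\Psi\in C(\mathbb R_+;E^5)$.

**Lemma 4.** *Every $u_0\in\mathcal X$ has a unique solution $u\in C(\mathbb R;\mathcal X)$.*

*Proof.* By symmetry it suffices to consider $t\ge0$. Let $\Psi$ be the solution of the linearized equation with $\hat\Psi(0)=1_{|p_1|\le1}v_0$. Then $\Psi\in C(\mathbb R;H^\infty)$ and $G=-6\Psi\Psi_x\in C(\mathbb R;E^5)$, while $u_0-\Psi(0)\in E^5$.

By (B), on bounded parts of its interval of existence the solution given by (A) is bounded in $H^{5,0}$, and $u_y$ is bounded in $H^{3,0}$. The inequality $\|\varphi\|_{L^\infty}^2\le C\|\varphi\|_{H^{1,0}}\|\varphi_y\|_{H^{1,0}}$ then bounds $u$, $u_x$ and $u_{xx}$. It also gives $\|u_y\|_{L^\infty}\le C\|u_{yy}\|_{H^{1,0}}^{1/2}$.

The nonlinear term in the equation for $u_{yy}$ is $6(uu_{yy}+u_y^2)_x$. Hence
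$$\frac d{dt}\|u_{yy}\|_{H^{1,0}}\le C\|u_{yy}\|_{H^{1,0}}+C\|u_y\|_{L^\infty}\|u_y\|_{H^{2,0}}\le C\big(1+\|u_{yy}\|_{H^{1,0}}\big).$$
So $u_y$ stays bounded, and the solution is global in $H^\infty$. Then $\langle p\rangle^n\,v*v$ is continuous in $t$ with values in $L^\infty$ for every $n$, and (3.9) gives $v\in C(\mathbb R;\mathcal Y)$. $\Box$

#### 3.3.2 The second operator in the Lax pair

For real $w$ with $w_x=u_y$, let
$$A=-4\partial_x^3+6u\partial_x+3u_x+3iw .$$
A direct computation gives
$$[\partial_t-A,L]=-\mathcal E,\qquad \mathcal E=u_t-6uu_x+u_{xxx}-3w_y.\tag{3.10}$$
Without constraints on the data, $\hat w=-p_2v/p_1$ need not be integrable. We therefore cut off small $p_1$ and fix the constant of integration by a phase. Write $T_{t,y}$ for the operator $T_y$ of the potential $u(t)$.

**Lemma 5.** *For all $t_0>0$, $y_0\in\mathbb R$ and $f\in L^2(\Gamma)$,*
$$\int dx\,|T_{t_0,y_0}f|^2=Q\big(e^{-ik^2y_0+4ik^3t_0}f\big).\tag{3.11}$$

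*Proof.* i) *The cutoff.* On $[0,t_0]$ put $v^\delta=1_{|p_1|>\delta}\,v$ and $\hat w^\delta=-p_2v^\delta/p_1$. By (3.9), $v^\delta$ is $C^1$ in $t$ with values in $\mathcal Y$. As $\delta\to0$ we have, in $\mathcal Y$ and uniformly in $t$,
$$v^\delta\to v,\qquad \hat{\mathcal E}^\delta=-3ip_1\big(1_{|p_1|>\delta}\,v*v-v^\delta*v^\delta\big)\to0 .$$
Since $\|u^\delta\|_{L^2}\le\|u_0\|_{L^2}$, Lemma 2 applies to $u^\delta$ with the same $\kappa_0$. For fixed $k\in\Gamma$, the functions $\mu^\delta$ and their $x$-derivatives converge uniformly to those of $\mu$.

Let $\Phi^\delta=e^\theta\mu^\delta$, so that $L^\delta\Phi^\delta=0$, and define $\zeta^\delta$ by
$$\Phi^\delta_t=A^\delta\Phi^\delta+e^\theta\zeta^\delta .$$
The constant term of $\mu^\delta$ cancels in $\zeta^\delta$, because $\partial_te^\theta=-4\partial_x^3e^\theta$. Hence $\hat\zeta^\delta$ lies in $L^1$ with any polynomial weight. By (3.10), $L^\delta(e^\theta\zeta^\delta)=\mathcal E^\delta\Phi^\delta$. This means that $\hat\zeta^\delta=g_kY$, where
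$$Y=v^\delta*\hat\zeta^\delta+\widehat{\mathcal E^\delta\mu^\delta}\in\mathcal Y,\qquad\text{that is,}\qquad(1-\mathcal V_k^\delta)Y=\widehat{\mathcal E^\delta\mu^\delta}.$$
By Lemma 2, $\zeta^\delta\to0$ uniformly, for each fixed $k$.

ii) *Restriction to a line.* Put $\beta=y_0/(12t_0)$ and restrict all functions to
$$t=t_0-\tau,\qquad y=12\beta t,\qquad0\le\tau\le t_0 .$$
Then $\partial_\tau=-\partial_t-12\beta\partial_y$. Let
$$\phi^\delta=\gamma^\delta(\tau)e^{i\beta x}\Phi^\delta,\qquad\gamma^\delta(\tau)=\exp\Big(3i\int_0^\tau d\tau'\,w^\delta\big|_{x=0}\Big).$$
Use step i) for $\Phi^\delta_t$, and use $\Phi^\delta_y=-i\Phi^\delta_{xx}+iu^\delta\Phi^\delta$. The second-order terms cancel. We find that $\phi^\delta$ solves (2.1) with
$$a=12\beta^2-6u^\delta,\qquad b=-8\beta^3-6\beta u^\delta-3\int_0^xdx'\,u^\delta_y,\tag{3.12}$$
up to a source that tends to zero locally uniformly.

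In particular, $\phi^\delta(\tau,0)$ is Lipschitz in $\tau$, uniformly in $\delta$. Take $k\in\Gamma$ so large that $|\mu^\delta-1|\le1/2$. Then $\gamma^\delta=(\phi^\delta/\Phi^\delta)|_{x=0}$ is equicontinuous. A subsequence converges uniformly to a function $\gamma$ that is continuous, unimodular and independent of $k$. We pass to the limit in the equation integrated in $\tau$. For every $k\in\Gamma$, the function $\gamma e^{i\beta x}e^\theta\mu$ then solves (2.1) with the coefficients (3.12), where $u$ replaces $u^\delta$. These coefficients satisfy the hypotheses of Lemma 1.

iii) *Superposition.* Multiply these solutions by $e^{-ik^2y_0+4ik^3t_0}f(k)/2\pi$ and integrate over $\Gamma$. The result is
$$\phi(\tau)=\gamma(\tau)e^{i\beta x}\,T_{t,y}\big(e^{(4ik^3-12i\beta k^2)\tau}f\big).$$
On $\Gamma$ the exponential is bounded uniformly in $\tau\in[0,t_0]$, and it has Gaussian decay for $\tau>0$. So for $\tau>0$ the function $\phi$ solves (2.1), and all its $x$-derivatives are $O(e^{\kappa x})$. By Lemma 2 iii), $\phi(\tau)\to\phi(0)$ in $L^2_\kappa$. Lemma 1 gives $N(0)=N(t_0)$, which is (3.11). $\Box$

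#### 3.3.3 The solution formula

*Proof of the Theorem.* Part i) is (3.11) with $y_0=0$.

Next take $f=e^{ikx}h$ in (3.11). This gives $Q(e^{-\theta}h)=\|\psi_h\|_{L^2}^2$, where $\psi_h$ is built from the potential $u(t)$ at the point $(x,y)$. Lemma 3 now gives the existence and uniqueness of $h_*$, and $m=1/\Lambda$. Putting $k=i\lambda$ in (3.8) and letting $\lambda\to\infty$, we obtain the second formula in (1.9). This proves ii).

For iii), take $z=i\lambda$. By Lemma 2 ii) with $k=-i\lambda$,
$$|\mu|^2=1+O(\lambda^{-2/3}),\qquad\lambda\,\partial_x|\mu|^2=-u+O(\lambda^{-2/3}).$$
Since $u_x$ is bounded, it follows that
$$2\lambda\Lambda=1+O(\lambda^{-2/3}),\qquad2\lambda^2\Lambda_x=-u(t,x,y)+O(\lambda^{-2/3}).$$
Hence $\lambda\,\partial_x\log m=-\lambda\Lambda_x/\Lambda=u+O(\lambda^{-2/3})$.

Finally, by iii) the form $Q$ determines $u(t)$ for all $t>0$. It therefore determines $u_0$ by continuity, which is iv). $\Box$

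The minimum can be computed from linear integral equations. Fix $t>0$, $x$ and $y$, and let $B_Rh$ be the restriction of $T_{0,0}(e^{-\theta}h)$ to $(-\infty,R)$. The kernel of $B_R$ is square integrable. So $G_R=B_R^*B_R$ is a nonnegative trace class operator on $\mathcal H$. Let $e_z(k)=i/(k-\bar z-2i\kappa)$ be the reproducing kernel of $\mathcal H$ at $z$, and let $\Pi_zh=h(z)e_z$.

**Corollary.** *For every $\epsilon>0$ the equation $(\epsilon+G_R)\varphi=e_z$ has a unique solution, and*
$$\frac1{m(t,x,y|z)}=\lim_{\epsilon\to0}\lim_{R\to\infty}\varphi(z),\qquad\varphi(z)=\frac{\det\big(1+\epsilon^{-1}(G_R+\Pi_z)\big)}{\det\big(1+\epsilon^{-1}G_R\big)}-1 .$$

*Proof.* Solvability follows from positivity, and the determinant formula holds because $\Pi_z$ has rank one. The number $1/\varphi(z)$ is the minimum of $\|B_Rh\|^2+\epsilon\|h\|^2$ under the condition $h(z)=1$. It is nondecreasing in $R$ and at most $m+\epsilon\|h_*\|^2$. So the minimizers are bounded in $\mathcal H$. A weak limit $h$ of them, along a sequence $R\to\infty$, satisfies $h(z)=1$ and $\|B_{R'}h\|^2\le\lim_R1/\varphi(z)$ for every $R'$. Hence
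$$m\le\lim_{R\to\infty}1/\varphi(z)\le m+\epsilon\|h_*\|^2.\qquad\Box$$

The following model computation is only an illustration and is not used in the proofs. Fix $k_1$ with $0<\eta=\mathrm{Im}\,k_1<\kappa$. Let $Q(e^{-\theta}h)=\int_0^\infty ds\,|\chi|^2$ if
$$h(k)=\frac{k-\bar k_1}{k-k_1}\int_0^\infty ds\,e^{iks}\chi(s),\qquad\chi\in L^2,$$
and the Laurent series of $e^{-\theta}h$ at $k_1$ has no constant term. Let $Q=\infty$ otherwise. The Laurent condition reads $\int ds\,\nu\chi=0$, where
$$\nu(s)=\Big(s-\frac1{2\eta}+Z\Big)e^{ik_1s},\qquad Z=x-2k_1y+12k_1^2t .$$
We have $\|\nu\|^2=\Delta/2\eta$ with $\Delta=|Z|^2+1/(4\eta^2)$. Projecting off $\bar\nu$, we find that (1.10) gives
$$u=2\partial_x\frac{|\nu(0)|^2}{\|\nu\|^2}=-2\partial_x^2\log\Delta ,$$
which is the lump. Here the whole solution comes from the set on which $Q$ is finite.

#### 3.3.4 The evolution version of KPI

Let $u_0$ be a real Schwartz function of any size. The function (1.10) then has the properties found in [5] and recalled after (1.3). As in [13], this reduces to the linear case.

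By (3.9), $u=U+V_x$, where $U$ solves the linearized equation with datum $u_0$ and
$$\hat V(t)=3\int_0^tdt'\,e^{-i(t-t')\omega}(v*v)(t').$$
This function is continuous in $t$ with values in $\mathcal Y$. By the Riemann–Lebesgue lemma, $V$ and $V_{yy}$ vanish as $x\to\pm\infty$. Moreover $V_{xt}=-V_{xxxx}+3V_{yy}+6uu_x$ is continuous through $t=0$.

By Section 2 of [5], $U_t+U_{xxx}=3\int_{-t\infty}^xdx'\,U_{yy}$, with one-sided limits at $t=0$, and $\int dx\,U=0$ for $t\ne0$. Adding the contributions of $U$ and $V_x$, we obtain (1.3) for all times, together with
$$\int dx\,u(t,x,y)=0\quad(t\ne0),\qquad u_t(+0,x,y)-u_t(-0,x,y)=3\int dx'\,\partial_y^2u_0(x',y).$$
The integrals over $x$ are understood as improper integrals.

## References

[1] B. B. Kadomtsev, V. I. Petviashvili, Sov. Phys. Dokl. 15 (1970) 539.

[2] V. S. Dryuma, JETP Lett. 19 (1974) 387.

[3] S. V. Manakov, Physica D 3 (1981) 420.

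[4] A. S. Fokas, M. J. Ablowitz, Stud. Appl. Math. 69 (1983) 211.

[5] M. Boiti, F. Pempinelli, A. Pogrebkov, *Solutions of the KPI equation with smooth initial data*, Inverse Problems 10 (1994) 505.

[6] M. Boiti, F. Pempinelli, A. Pogrebkov, *Properties of solutions of the KPI equation*, arXiv:patt-sol/9311003.

[7] X. Zhou, *Inverse scattering transform for the time dependent Schrödinger equation with applications to the KPI equation*, Commun. Math. Phys. 128 (1990) 551.

[8] A. S. Fokas, L.-Y. Sung, *The Cauchy problem for the Kadomtsev–Petviashvili-I equation without the zero mass constraint*, Math. Proc. Cambridge Philos. Soc. 125 (1999) 113.

[9] S. Donmazov, J. Liu, P. Perry, *Large-time asymptotics for the Kadomtsev–Petviashvili I equation*, arXiv:2409.14480.

[10] J. Villarroel, M. J. Ablowitz, Commun. Math. Phys. 207 (1999) 1.

[11] A. D. Ionescu, C. E. Kenig, D. Tataru, Invent. Math. 173 (2008) 265.

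[12] Z. Guo, L. Molinet, *On the well-posedness of the KP-I equation*, arXiv:2404.12364.

[13] L. Molinet, J.-C. Saut, N. Tzvetkov, *Remarks on the mass constraint for KP type equations*, SIAM J. Math. Anal. 39 (2007) 627.

[14] X. Zhou, *Direct and inverse scattering transforms with arbitrary spectral singularities*, Comm. Pure Appl. Math. 42 (1989) 895.

[15] S. Grudsky, A. Rybkin, *Soliton theory and Hankel operators*, SIAM J. Math. Anal. 47 (2015) 2283.

[16] R. Killip, M. Vişan, X. Zhang, *Low regularity conservation laws for integrable PDE*, arXiv:1708.05362.

[17] B. Eichinger, *Asymptotics for Christoffel functions associated to continuum Schrödinger operators*, arXiv:2204.05633.

[18] P. G. Grinevich, A. Yu. Orlov, in *Problems of Modern Quantum Field Theory*, Springer (1989) 86.

[19] T. Kato, *On the Cauchy problem for the (generalized) Korteweg–de Vries equation*, Adv. Math. Suppl. Stud. 8 (1983) 93.

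[20] L. Escauriaza, C. E. Kenig, G. Ponce, L. Vega, *Hardy's uncertainty principle, convexity and Schrödinger evolutions*, arXiv:0802.1608.

[21] P. Gérard, *An explicit formula for the Benjamin–Ono equation*, Tunis. J. Math. 5 (2023) 593.

[22] R. J. Iório Jr., W. V. L. Nunes, *On equations of KP-type*, Proc. Roy. Soc. Edinburgh A 128 (1998) 725.
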